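\documentclass{elsarticle}
\usepackage{latexsym,amssymb,amsmath}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newdefinition{rmk}{Remark}
\newproof{pf}{Proof}

\begin{document}
\title{Global regularity for the 2D MHD equations with only horizontal dissipation and horizontal magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible MHD equations in the plane when viscosity and magnetic diffusion act only in the horizontal direction, with the same coefficient. We prove global well posedness for initial data of any size in $H^m$, for every integer $m\ge 1$; in particular, smooth solutions do not blow up. This answers the question left open by Cao, Regmi and Wu. For $m\ge3$ the result remains true when the fluid is also driven by a temperature which has no diffusion and is initially in $H^{m-1}$. The solutions depend continuously on the data.
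\end{abstract}

\maketitle

\section{Introduction}
The incompressible magnetohydrodynamic (MHD) equations in $\mathbb R^2$ with anisotropic dissipation are
\begin{equation}\label{gen}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-\nu_1\partial_1^2u-\nu_2\partial_2^2u+\nabla p=(b\cdot\nabla)b\\
\partial_t b+(u\cdot\nabla)b-\eta_1\partial_1^2b-\eta_2\partial_2^2b=(b\cdot\nabla)u\\
\nabla\cdot u=\nabla\cdot b=0
\end{cases}
\end{equation}
Here $u=(u_1,u_2)$ is the velocity, $b=(b_1,b_2)$ the magnetic field and $p$ the total pressure; the coefficients $\nu_i,\eta_i$ are non negative.

When the four coefficients are positive, global regularity is classical (see \cite{ST}). Cao and Wu \cite{CW11} proved that two of them suffice if they refer to different directions, that is, if $\nu_1,\eta_2>0$ or $\nu_2,\eta_1>0$. Further mixed cases are treated in \cite{DZ}. Much less is known when viscosity and magnetic diffusion act in the same direction. Cao, Regmi and Wu \cite{CRW} studied the system
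\begin{equation}\label{MHD}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-\partial_1^2u+\nabla p=(b\cdot\nabla)b\\
\partial_t b+(u\cdot\nabla)b-\partial_1^2b=(b\cdot\nabla)u\\
\nabla\cdot u=\nabla\cdot b=0
\end{cases}
\end{equation}
They bounded $u_1,b_1$ in every $L^r$ with $r<\infty$, giving $\sqrt{r\log r}$ as the order of growth. They also showed that a solution stays regular as long as $u_1,b_1\in L^2(0,T;L^\infty)$, and they obtained global regularity for a slightly regularized system. For \eqref{MHD} itself they left the question open; see also the survey \cite{Wu}. Global solutions for small data in a strip were constructed by Paicu and Zhu \cite{PZ}. As far as we know, the case of large data has remained open.

The corresponding questions for the Boussinesq equations are better understood. Horizontal viscosity alone gives global solutions (see \cite{DP,LLT}), and so does vertical viscosity together with vertical thermal diffusion (see \cite{CW13,LT}). It costs little to include buoyancy in our analysis, so we also consider
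\begin{equation}\label{MHDB}
\begin{cases}
\partial_t u+(u\cdot\nabla)u-\partial_1^2u+\nabla p=(b\cdot\nabla)b+\theta e_2\\
\partial_t b+(u\cdot\nabla)b-\partial_1^2b=(b\cdot\nabla)u\\
\partial_t\theta+u\cdot\nabla\theta=0\\
\nabla\cdot u=\nabla\cdot b=0
\end{cases}
\end{equation}
where $e_2=(0,1)$. This is \eqref{MHD} when $\theta=0$, and it is the system of \cite{DP} when $b=0$.

Our main result is the following.

\begin{thm}\label{main}
Let $m\ge1$ be an integer and let $u_0,b_0\in H^m(\mathbb R^2)$ be divergence free. Then \eqref{MHD} has a unique global solution such that, for every $T>0$,
\[
u,b\in L^\infty(0,T;H^m),\qquad \partial_1u,\partial_1b\in L^2(0,T;H^m).
\]
If $m\ge3$ and $\theta_0\in H^{m-1}$, the same holds for \eqref{MHDB}, with $\theta\in L^\infty(0,T;H^{m-1})$. For both systems, data belonging to every $H^m$ give global smooth solutions.
\end{thm}

\begin{rmk}
By rescaling, the result for \eqref{MHD} covers \eqref{gen} with $\nu_1=\eta_1>0$ and $\nu_2=\eta_2=0$. Exchanging the coordinates gives the case of vertical dissipation. As in \cite{CRW}, the equality of the two coefficients is used in an essential way. We prove nothing for $\nu_1\ne\eta_1$.
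\end{rmk}

The proof adapts the scheme of Bessaih and Ferrario \cite{BF} for a critical regularized 3D Boussinesq system without diffusion. They first obtain a bound which involves only Lebesgue norms of the transported unknown. Then they estimate derivatives, keeping the temperature at a lower order than the velocity, and the Br\'ezis-Gallouet-Wainger inequality turns this into a differential inequality for a logarithm.

In \eqref{MHD} the role of the transported unknown is played by $u_1\pm b_1$. These functions have no vertical diffusion, but the pressure acts on them, so their $L^r$ norms are not conserved. If $M(r)$ bounds these norms, the logarithm $y$ of the $H^1$ norm satisfies roughly $y'\le M(y)^2$. We therefore need the Osgood condition $\int^\infty M(r)^{-2}dr=\infty$. The difficulty is that the bounds in a fixed Lebesgue space control $\nabla p$ in $L^2(0,T;L^s)$ only for $s<2$, with constants that degenerate as $s\to2$.

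The new point is that the $L^r$ norm is sensitive only to the frequencies of the pressure in a narrow window around $\sqrt r$. The windows associated with $r=4^n$ overlap very little, so they have to share the available dissipation. This gives the Osgood condition with room to spare. Once the $H^1$ norm is bounded, the scheme of \cite{BF} is applied a second time to reach the higher norms.

Several ingredients come from earlier work. The bounds for a fixed Lebesgue exponent and the differential inequality for the $H^1$ norm go back to \cite{CRW}. Tracking the growth in $r$ by splitting the pressure in frequency is due to Cao and Wu \cite{CW13}. Anisotropic logarithmic inequalities like Lemma \ref{BGW} were used in \cite{CLT,LT}, and the bound of order $\sqrt r$ for the vorticity in \cite{DP}. Summing the dissipation over dyadic shells to reach an Osgood condition is in the spirit of \cite{BMR}. All the nonlinear estimates that we need are proved here.

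Section 2 fixes the notation, rewrites the equations and collects standard inequalities. Section 3 contains the estimates in Lebesgue spaces, the main one being Theorem \ref{growth}. In Section 4 we bound the Sobolev norms, prove uniqueness and continuous dependence, and deduce Theorem \ref{main}. Three linear lemmas are postponed to Section 5.

\section{Mathematical framework}
We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb R^2)$ and $L^q_TX$ for $L^q(0,T;X)$. We set $\Lambda=(1-\Delta)^{1/2}$ and $H^\infty=\bigcap_mH^m$, and $\Pi$ is the Leray projection. The norm of $L^q_hL^s_v$ is obtained by taking first the $L^s$ norm in $x_2$ and then the $L^q$ norm in $x_1$; in $L^s_vL^q_h$ the order is reversed. Unless otherwise indicated, $C$ is an absolute constant.

In the Els\"asser variables $z^\pm=u\pm b$, system \eqref{MHDB} becomes
\begin{equation}\label{S}
\begin{cases}
\partial_tz^\pm+(z^\mp\cdot\nabla)z^\pm-\partial_1^2z^\pm+\nabla p=\theta e_2\\
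\partial_t\theta+u\cdot\nabla\theta=0\\
\nabla\cdot z^\pm=0,\qquad u=\frac12(z^++z^-)
\end{cases}
\end{equation}
We put $z=(z^+,z^-)$ and $z_i=(z_i^+,z_i^-)$ for $i=1,2$; the initial data are denoted by $z_0,\theta_0$. Since $\partial_2z_2=-\partial_1z_1$, we have
\begin{equation}\label{div}
|\nabla z_2|=|\partial_1z| .
\end{equation}

\begin{definition}
A strong solution on $[0,T]$ is a distributional solution of \eqref{S} such that
\[
z\in L^\infty_TH^1,\qquad\partial_1z\in L^2_TH^1,\qquad\theta\in L^\infty_TH^2 .
\]
It is called smooth if $z,\theta\in C^\infty([0,T];H^\infty)$.
\end{definition}

For data in $H^\infty$ there is a smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|z\|_{H^3}+\|\theta\|_{H^3}$ is unbounded on this interval. This follows from the usual energy method (see \cite[Chapter 3]{MB}), in which the term $\partial_1^2z$ has the good sign.

The next lemma shows that almost all the pressure is generated by horizontal derivatives.

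\begin{lemma}\label{press}
For a smooth solution, set $g=\Pi(\theta e_2)$ and
\begin{gather*}
Q_1=z_1^+z_1^--z_2^+z_2^-,\qquad Q_2=z_1^+z_2^-+z_2^+z_1^-,\\
\pi=(-\Delta)^{-1}\partial_1(\partial_1Q_1+\partial_2Q_2),\qquad
\tilde\pi=(-\Delta)^{-1}\partial_1(\partial_2Q_1-\partial_1Q_2).
\end{gather*}
Then
\begin{align}
\nabla p&=\nabla\pi-\nabla(z_2^+z_2^-)+\theta e_2-g,\label{gradp}\\
\partial_tz_1^\pm+z^\mp\cdot\nabla z_1^\pm-\partial_1^2z_1^\pm&=\partial_1(z_2^+z_2^--\pi)+g_1,\label{z1}\\
\partial_tz_2^\pm-\partial_1^2z_2^\pm&=\partial_1(z_1^\pm z_2^\mp-\tilde\pi)+g_2.\label{z2}
\end{align}
\end{lemma}
\begin{pf}
The divergence of the first equation in \eqref{S} gives
\[
-\Delta p=\sum_{i,j}\partial_i\partial_j(z_i^-z_j^+)-\partial_2\theta
=\partial_1(\partial_1Q_1+\partial_2Q_2)+\Delta(z_2^+z_2^-)-\partial_2\theta .
\]
This yields \eqref{gradp} and \eqref{z1}. In the equation for $z_2^\pm$ the terms $\partial_2(z_2^+z_2^-)$ cancel, and the right hand side is $-\partial_1(z_1^\mp z_2^\pm)-\partial_2\pi+g_2$. Since $\partial_2\pi=\partial_1(\tilde\pi-Q_2)$, we obtain \eqref{z2}.
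\hfill$\Box$
\end{pf}

The vorticities $\omega^\pm=\partial_1z_2^\pm-\partial_2z_1^\pm$ satisfy
\begin{equation}\label{vort}
\partial_t\omega^\pm+z^\mp\cdot\nabla\omega^\pm-\partial_1^2\omega^\pm=\mathcal N^\pm+\partial_1\theta,
\end{equation}
where
\[
\mathcal N^\pm=\partial_1z_1^\pm\,(\partial_2z_1^\mp+\partial_1z_2^\mp)-\partial_1z_1^\mp\,(\partial_2z_1^\pm+\partial_1z_2^\pm).
\]
With $\omega=(\omega^+,\omega^-)$ we have the pointwise bounds
\begin{equation}\label{point}
|\nabla z|\le C(|\omega|+|\partial_1z|),\qquad|\mathcal N^\pm|\le C|\partial_1z|\,(|\omega|+|\partial_1z|).
\end{equation}

We close the section with some standard tools.

\medskip\noindent{\bf Anisotropic inequalities.}
The one dimensional inequality $\sup|f|^q\le q\int|f|^{q-1}|f'|$ gives
\begin{equation}\label{A1}
\|f\|_{L^\infty_hL^2_v}^2\le2\|f\|_2\|\partial_1f\|_2,\qquad
\|f\|^2_{L^\infty_vL^2_h}\le\|f\|^2_{L^2_hL^\infty_v}\le2\|f\|_2\|\partial_2f\|_2 .
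\end{equation}
Therefore
\begin{equation}\label{A2}
\|f_1f_2\|_2^2\le4\|f_1\|_2\|\partial_2f_1\|_2\|f_2\|_2\|\partial_1f_2\|_2 .
\end{equation}
Together with the Gagliardo-Nirenberg inequality it also gives, for $2\le q<\infty$,
\begin{equation}\label{A3}
\|f\|^q_{L^q_hL^\infty_v}\le q\|f\|_{2q-2}^{q-1}\|\partial_2f\|_2\le C_q\|f\|_2\|\nabla f\|_2^{q-1}.
\end{equation}

\medskip\noindent{\bf Sobolev and Bernstein inequalities} (see \cite{BCD}).
We have
\begin{equation}\label{Sob}
\|f\|_r\le C\sqrt r\,\|f\|_{H^1},\qquad2\le r<\infty .
\end{equation}
Let $\chi$ be smooth, radial and radially non increasing, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $S_k$ be the Fourier multiplier $\chi(2^{-k}\xi)$, and set $P_0=S_0$ and $P_k=S_k-S_{k-1}$ for $k\ge1$. The blocks $P_k^h$ are defined in the same way in the variable $x_1$ alone. If $\hat f$ is supported in $|\xi|\le2^{k+1}$, then
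\[
\|f\|_q\le C2^{2k(\frac1s-\frac1q)}\|f\|_s,\qquad1\le s\le q\le\infty,
\]
with $C$ independent of $s$ and $q$. In particular,
\begin{equation}\label{Bern}
\|P_kf\|_r\le C\|\nabla P_kf\|_2,\qquad k\ge1,\quad2\le r\le\infty .
\end{equation}

\medskip\noindent{\bf Commutator estimate} (see \cite{KP,KPV}).
If $s>0$ and $(q_1,q_2)$ is $(2,\infty)$ or $(4,4)$, then
\begin{equation}\label{comm}
\|\Lambda^s(f_1f_2)-f_1\Lambda^sf_2\|_2\le C_s\big(\|\nabla f_1\|_\infty\|\Lambda^{s-1}f_2\|_2+\|\Lambda^sf_1\|_{q_1}\|f_2\|_{q_2}\big).
\end{equation}

\section{Estimates in Lebesgue spaces}
In this section $(z,\theta)$ is a smooth solution on $[0,T]$. The letter $K$ denotes constants which depend only on upper bounds for $T$, $\|z_0\|_{H^1}$ and $\|\theta_0\|_{H^1}$. In particular, they never depend on the Lebesgue exponent $r$.

The transport equation gives $\|\theta(t)\|_q=\|\theta_0\|_q$ for $2\le q\le\infty$. Hence $\|g(t)\|_q\le K$ for $q=2,8,16$. The energy estimate reads
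\begin{equation}\label{energy}
\sup_{0\le t\le T}\|z(t)\|_2^2+\int_0^Td(t)^2dt\le K,\qquad\text{where } d=\|\partial_1z\|_2=\|\nabla z_2\|_2 .
\end{equation}
We start with one fixed exponent, and with the vertical components.

\begin{thm}\label{fixed}
For $0\le t\le T$ and $2\le r<\infty$ we have
\[
\|z(t)\|_{16}\le K,\qquad\|z_2(t)\|_r\le K\sqrt r .
\]
\end{thm}
\begin{pf}
Let $q=16$. Summing over the four components $f=z_i^\pm$, set
\[
\Phi=\sum\|f\|_q^q,\qquad D^2=\sum\|\partial_1|f|^{q/2}\|_2^2 .
\]
Multiply \eqref{z1} and \eqref{z2} by $|f|^{q-2}f$ and integrate by parts in $x_1$. The Young and H\"older inequalities give, for some $c>0$,
\[
\Phi'+cD^2\le C\Phi^{1-\frac2q}\Big(\|\pi\|_q^2+\|\tilde\pi\|_q^2+\big\||z||z_2|\big\|_q^2\Big)+K\Phi^{1-\frac1q}.
\]
We have $|\partial_1Q|\le C|z||\partial_1z|$. By the Hardy-Littlewood-Sobolev inequality, with $\frac1s=\frac12+\frac1q$,
\[
\|\pi\|_q+\|\tilde\pi\|_q\le C\|\partial_1Q\|_s\le C\Phi^{\frac1q}d .
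\]
Next, \eqref{A3} applied to $z_2^\pm$ and \eqref{A1} applied to $|f|^{q/2}$ give
\[
\|fz_2^\pm\|_q^q\le\|z_2^\pm\|^q_{L^q_hL^\infty_v}\big\||f|^{q/2}\big\|^2_{L^\infty_hL^2_v}\le Kd^{\,q-1}\Phi^{\frac12}D .
\]
Consequently
\[
C\Phi^{1-\frac2q}\big\||z||z_2|\big\|_q^2\le K(d^2\Phi)^{1-\frac1q}D^{\frac2q}\le cD^2+Kd^2\Phi .
\]
Thus $\Phi'\le K(1+d^2)(1+\Phi)$, and the first bound follows from \eqref{energy}.

For the second one, let $w=z-e^{t\partial_1^2}z_0$. This field is divergence free, and it is bounded by $K$ in $L^2\cap L^8$. The Calder\'on-Zygmund theorem gives $\|z_1^\pm z_2^\mp-\tilde\pi\|_8\le C\|z\|_{16}^2\le K$. By \eqref{z2} and Lemma \ref{heat},
\[
\|P_k^hw_2\|_8\le K2^{-k},\qquad\|\partial_2P_k^hw_2\|_8=\|\partial_1P_k^hw_1\|_8\le K2^k .
\]
The same lemma then yields $\|P_k^hw_2\|_\infty\le K2^{-5k/8}$. Summing over $k$, we find $\|w_2\|_\infty\le K$, hence $\|w_2\|_r\le K$ for all $r\ge2$. Finally, $\|e^{t\partial_1^2}z_0\|_r\le K\sqrt r$ by \eqref{Sob}.
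\hfill$\Box$
\end{pf}

We now turn to the growth of
\[
M(r)=1+\sup_{0\le t\le T}\|z(t)\|_r .
\]

\begin{thm}[Growth of the Lebesgue norms]\label{growth}
For every integer $n\ge1$,
\begin{equation}\label{crude}
M(4^n)\le K4^{3n/5}.
\end{equation}
Moreover, for every integer $L\ge64$,
\begin{equation}\label{osgood}
\sum_{n=L}^{2L-1}\frac{4^n}{M(4^n)^2}\ge\frac{\sqrt L}{K}.
\end{equation}
\end{thm}
\begin{pf}
{\it Step 1: the pressure.} For $k\ge1$ put
\[
\mu_k=\|\nabla P_kp\|_{L^2_TL^2},\qquad\sigma_k=\|\nabla S_kp\|_{L^2_TL^2},\qquad\beta_k=\|P_kp\|_{L^\infty_TL^\infty}.
\]
The symbols of $P_0,\dots,P_k$ are non negative and add up to that of $S_k$, so
\begin{equation}\label{orth}
\sum_{j=1}^k\mu_j^2\le\sigma_k^2 .
\end{equation}
We claim that, for all $4\le q<\infty$ and with $K$ independent of $q$,
\begin{equation}\label{pq}
\sigma_k\le K2^{2k/q}M(q),\qquad\beta_k\le K2^{4k/q}M(q)^2 .
\end{equation}
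Indeed, if $\frac1s=\frac12+\frac1q$, then \eqref{div} gives
\[
\|\partial_1Q\|_s+\|\nabla(z_2^+z_2^-)\|_s\le CM(q)\,d .
\]
The operator $\nabla(-\Delta)^{-1}\nabla\cdot{}$ is bounded on $L^2$. So \eqref{gradp} and the Bernstein inequality from $L^s$ to $L^2$ yield
\[
\|\nabla S_kp\|_2\le C2^{2k/q}M(q)\,d+\|\theta_0\|_2,
\]
and the first bound follows from \eqref{energy}. For the second one we write
\[
P_kp=\sum_{i,j}P_k(-\Delta)^{-1}\partial_i\partial_j(z_i^-z_j^+)+P_k\Delta^{-1}\partial_2\theta .
\]
The operators in the sum are convolutions with dilates of fixed Schwartz functions. Hence they map $L^{q/2}$ to $L^\infty$ with norm at most $C2^{4k/q}$. The last term is bounded by $C\|\theta_0\|_2$. This proves \eqref{pq}.

Taking $q=16$ and using Theorem \ref{fixed}, we obtain
\begin{equation}\label{p16}
\sigma_k\le K2^{k/8},\qquad\beta_k\le K2^{k/4}.
\end{equation}

{\it Step 2: three ranges of frequencies.} Let $r=4^n$ and let $1\le i\le l$ be integers. By \eqref{S},
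\[
\partial_tz_1^\pm+z^\mp\cdot\nabla z_1^\pm-\partial_1^2z_1^\pm=-\partial_1p=F+\partial_1(G+H),
\]
where
\[
F=-\partial_1S_ip,\qquad G=-\sum_{i<k\le l}P_kp,\qquad H=-\sum_{k>l}P_kp .
\]
The Bernstein inequality, \eqref{Bern} and \eqref{p16} give
\begin{gather*}
\|F\|_{L^1_TL^r}\le K2^i\sigma_i,\qquad
\|G\|^2_{L^2_TL^r}\le C(l-i)\sum_{i<k\le l}\mu_k^2,\\
\|H\|_{L^2_TL^2}\le C\sum_{k>l}2^{-k}\sigma_k\le K .
\end{gather*}
By \eqref{A1}, at every time,
\[
\|P_kp\|^2_{L^\infty_vL^4_h}\le\|P_kp\|_\infty\|P_kp\|_{L^\infty_vL^2_h}\le C\beta_k2^{-k/2}\|\nabla P_kp\|_2 .
\]
Therefore
\[
\|H\|_{L^{8/3}_TL^\infty_vL^4_h}\le K\|H\|_{L^4_TL^\infty_vL^4_h}\le K\sum_{k>l}2^{-k/4}(\beta_k\sigma_k)^{1/2}.
\]
We apply Lemma \ref{Lr} to $z_1^\pm$ and divide by $\sqrt r=2^n$. The initial data are bounded by \eqref{Sob}, and $z_2$ by Theorem \ref{fixed}. The result is
\begin{multline}\label{key}
2^{-n}M(4^n)\le K\Big[1+2^{i-n}\sigma_i+\Big((l-i)\sum_{i<k\le l}\mu_k^2\Big)^{1/2}\\
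+\sum_{k>l}2^{(n-k)/4}(\beta_k\sigma_k)^{1/2}\Big].
\end{multline}

{\it Step 3: a first bound.} Take $i=l=n$ in \eqref{key}. By \eqref{p16},
\[
2^{-n}M(4^n)\le K\Big[2^{n/8}+2^{n/4}\sum_{k>n}2^{-k/16}\Big]\le K2^{3n/16}.
\]
Since $\frac{19}{32}<\frac35$, this proves \eqref{crude}.

We feed this back into the pressure. Given $k\ge1$, let $q$ be the power of $4$ such that $k<q\le4k$. Then \eqref{pq} and \eqref{crude} give
\begin{equation}\label{ppol}
\sigma_k\le Kk^{3/5},\qquad\beta_k\le Kk^{6/5}.
\end{equation}

{\it Step 4: narrow windows.} Let $L\ge64$ and $J=\lceil4\log_2L\rceil$, so that $J\le L/2$ and $2^J\ge L^4$. For $L\le n<2L$ we use \eqref{key} with $i=n-J$ and $l=n+J$. By \eqref{ppol}, the frequencies outside the window are harmless:
\[
2^{-J}\sigma_{n-J}\le K,\qquad
\sum_{k>n+J}2^{(n-k)/4}(\beta_k\sigma_k)^{1/2}\le K2^{-J/4}L^{9/10}\le K .
\]
Hence
\[
4^{-n}M(4^n)^2\le K\Big(1+J\sum_{|k-n|\le J}\mu_k^2\Big).
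\]
We sum over $n$. Each $k$ occurs at most $2J+1$ times, and $1\le k\le3L$. By \eqref{orth} and \eqref{ppol},
\[
\sum_{n=L}^{2L-1}4^{-n}M(4^n)^2\le K(L+J^2\sigma_{3L}^2)\le K(L+J^2L^{6/5})\le KL^{3/2}.
\]
By the Cauchy-Schwarz inequality, the product of this sum and the sum in \eqref{osgood} is at least $L^2$. This proves \eqref{osgood}.
\hfill$\Box$
\end{pf}

\section{Regular solutions: global bounds, uniqueness and dependence on the data}
The decisive step is the bound in $H^1$. In its statement, $K$ has the same meaning as in Section 3.

\begin{thm}\label{H1}
A smooth solution on $[0,T]$ satisfies
\[
\sup_{0\le t\le T}\|z(t)\|_{H^1}^2+\int_0^T\|\partial_1z(t)\|_{H^1}^2dt\le K .
\]
\end{thm}
\begin{pf}
Set $X=e+\|z\|_{H^1}^2$ and $Y=\|\partial_1z\|_{H^1}^2$. Recall that $\|\omega\|_2=\|\nabla z\|_2$ and $\|\partial_1\omega\|_2=\|\partial_1\nabla z\|_2$. We multiply \eqref{vort} by $\omega^\pm$. Every term of $\mathcal N^\pm$ contains a factor $\partial_1z_1^+$ or $\partial_1z_1^-$, so an integration by parts in $x_1$ gives
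\[
\Big|\int(\mathcal N^\pm+\partial_1\theta)\,\omega^\pm dx\Big|\le C\|z_1\|_\infty X^{1/2}Y^{1/2}+\|\theta_0\|_2Y^{1/2}.
\]
Adding the energy identity and using the Young inequality, we get
\[
X'+Y\le K(1+\|z_1\|_\infty^2)X .
\]
Let $r=4^n$ with $n\ge2$. By Lemma \ref{BGW},
\[
X'+Y\le KM(r)^2X\,(X+Y)^{4/r}\le\tfrac12(X+Y)+\big(2KM(r)^2X\big)^{1+\frac4{r-4}} .
\]
If $X\le e^r$, then \eqref{crude} shows that $\big(2KM(r)^2X\big)^{4/(r-4)}$ is bounded independently of $n$. Thus
\begin{equation}\label{logX}
X'+\tfrac12Y\le KM(4^n)^2X\qquad\text{whenever }\log X\le4^n .
\end{equation}

Let $L\ge64$ be such that $\log X(0)\le4^{L-1}$, and suppose that $\log X$ reaches the value $4^{2L-1}$ on $[0,T]$. For $L-1\le n\le2L-1$, let $t_n$ be the first time at which $\log X=4^n$. Integrating \eqref{logX} over $[t_{n-1},t_n]$, we find
\[
t_n-t_{n-1}\ge\frac{4^n-4^{n-1}}{KM(4^n)^2},\qquad L\le n\le 2L-1 .
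\]
Summing and using \eqref{osgood}, we obtain $T\ge\sqrt L/K$.

This is false when $L$ is large enough, in terms of $T$, $\|z_0\|_{H^1}$ and $\|\theta_0\|_{H^1}$ only. For such an $L$ we have $\log X<4^{2L-1}$ on $[0,T]$. The bound for $\int_0^TY\,dt$ now follows from \eqref{logX} and \eqref{crude} with $n=2L$.
\hfill$\Box$
\end{pf}

\begin{rmk}
The proof uses only a polynomial bound for $M(r)$ and the divergence of $\sum_n4^nM(4^n)^{-2}$. A bound of order $\sqrt{r\log r}$, as stated in \cite{CRW} for \eqref{MHD}, has these two properties as well. We have not relied on it. Theorem \ref{growth} is proved independently, allows for the temperature, and has constants that depend only on the $H^1$ norms of the data.
\end{rmk}

For the higher norms we follow \cite{BF} and keep $\theta$ one derivative below $z$.

\begin{thm}[Higher regularity]\label{Hm}
Let $m\ge2$ be an integer. A smooth solution on $[0,T]$ satisfies
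\[
\sup_{0\le t\le T}\big(\|z(t)\|_{H^m}^2+\|\theta(t)\|_{H^{m-1}}^2\big)+\int_0^T\|\partial_1z(t)\|_{H^m}^2dt\le K_m,
\]
where $K_m$ depends only on $m$ and on upper bounds for $T$, $\|z_0\|_{H^m}$, $\|\theta_0\|_{H^{m-1}}$ and $\|\theta_0\|_\infty$.
\end{thm}
\begin{pf}
In this proof $K$ may also depend on $\|z_0\|_{H^2}$ and $\|\theta_0\|_\infty$. We keep the notation $Y=\|\partial_1z\|_{H^1}^2$; by Theorem \ref{H1}, $\int_0^TY\,dt\le K$.

{\it Step 1: the vorticity in $L^4$.} Let $\Psi=1+\sum_\pm\|\omega^\pm\|_4^4$ and $\Gamma=\sum_\pm\|\partial_1(\omega^\pm)^2\|_2^2$. By \eqref{A2} and the embedding $H^1\subset L^8$,
\[
\int|\partial_1z||\omega|^4dx\le CY^{1/2}\Psi^{3/4}\Gamma^{1/4},\qquad
\int|\partial_1z|^2|\omega|^3dx\le CY\Psi^{3/4}.
\]
Multiplying \eqref{vort} by $(\omega^\pm)^3$ and using \eqref{point}, we get
\[
\Psi'+3\Gamma\le C\big(Y^{1/2}\Psi^{3/4}\Gamma^{1/4}+Y\Psi^{3/4}+\|\theta_0\|_4\Psi^{1/4}\Gamma^{1/2}\big).
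\]
Hence $\Psi'\le K(1+Y)\Psi$ and $\Psi\le K$. By the Calder\'on-Zygmund theorem and the Sobolev embedding, $\|\nabla z\|_4+\|z\|_\infty\le K$.

{\it Step 2: the horizontal derivatives.} The field $w=z-e^{t\partial_1^2}z_0$ solves
\[
\partial_tw^\pm-\partial_1^2w^\pm=\Pi\big(\theta e_2-(z^\mp\cdot\nabla)z^\pm\big).
\]
By Step 1, the right hand side and $\partial_2w$ are bounded by $K$ in $L^4$. Lemma \ref{heat} gives $\|P_k^hw\|_4\le K4^{-k}$, and then $\|P_k^hw\|_\infty\le K2^{-5k/4}$. So $\|\partial_1w\|_\infty\le K$. By \eqref{A1} we also have
\[
\|e^{t\partial_1^2}\partial_1z_0\|_\infty\le Ct^{-1/4}\|\partial_1z_0\|_{L^\infty_vL^2_h}\le Kt^{-1/4}.
\]
Interpolating with the $L^2$ bound of Theorem \ref{H1}, we obtain
\begin{equation}\label{d1z}
\|\partial_1z(t)\|_r\le Kt^{-1/4},\qquad2\le r\le\infty .
\end{equation}

{\it Step 3: the vorticity in $L^r$.} We apply Lemma \ref{Lr} to \eqref{vort} on $[0,t]$, with $F=\mathcal N^\pm$, $G=\theta$ and $H=0$. By \eqref{Sob}, \eqref{point} and \eqref{d1z},
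\[
\|\omega(t)\|_r\le K\sqrt r+K\int_0^t\big(s^{-1/4}\|\omega(s)\|_r+s^{-1/2}\big)ds .
\]
The Gronwall lemma gives $\|\omega(t)\|_r\le K\sqrt r$ for $2\le r<\infty$.

Set $W=e+\|z\|_{H^2}^2+\|\theta\|_{H^1}^2$ and $V=\|\partial_1z\|_{H^2}^2$. We use Lemma \ref{BGW} for $\omega$ with $r=2\log(W+V)$. Together with \eqref{point} and \eqref{d1z}, this yields
\begin{equation}\label{lip}
\|\nabla z\|_\infty\le K\big(t^{-1/4}+\log(W+V)\big).
\end{equation}

{\it Step 4: the Sobolev norms.} By \eqref{div},
\[
\Big|\int\Lambda^m\theta\,\Lambda^mz_2^\pm\,dx\Big|\le\|\theta\|_{H^{m-1}}\|z_2\|_{H^{m+1}}
\le\|\theta\|_{H^{m-1}}\big(\|z\|_{H^m}+\|\partial_1z\|_{H^m}\big).
\]
So the energy estimate in $H^m$ and \eqref{comm} give
\begin{equation}\label{zm}
\frac d{dt}\|z\|_{H^m}^2+\|\partial_1z\|_{H^m}^2\le C_m(1+\|\nabla z\|_\infty)\|z\|_{H^m}^2+C\|\theta\|_{H^{m-1}}^2 .
\end{equation}
Differentiating the transport equation, we also have
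\begin{equation}\label{gradth}
\frac d{dt}\|\nabla\theta\|_q\le C\|\nabla z\|_\infty\|\nabla\theta\|_q,\qquad q=2,4 .
\end{equation}
Take $m=2$ and $q=2$. By \eqref{lip},
\[
W'+V\le K\Big(t^{-1/4}+\log W+\log\big(1+\tfrac VW\big)\Big)W\le\tfrac12V+K\big(t^{-1/4}+\log W\big)W .
\]
This is a linear differential inequality for $\log W$. Hence $W\le K$ and $\int_0^TV\,dt\le K$, which is the statement for $m=2$. Going back to \eqref{lip}, we find $\int_0^T\|\nabla z\|_\infty dt\le K$.

Let now $m\ge3$. By \eqref{gradth}, $\|\nabla\theta\|_4\le K_m$. By \eqref{comm} with $(q_1,q_2)=(4,4)$,
\[
\frac d{dt}\|\theta\|_{H^{m-1}}^2\le C_m\|\nabla z\|_\infty\|\theta\|_{H^{m-1}}^2+K_m\|z\|_{H^m}\|\theta\|_{H^{m-1}} .
\]
Adding \eqref{zm} and applying the Gronwall lemma completes the proof.
\hfill$\Box$
\end{pf}

\begin{thm}[Uniqueness and continuous dependence]\label{uniq}
Let $(z,\theta)$ and $(\bar z,\bar\theta)$ be strong solutions on $[0,T]$. Set
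\[
Z=\|z-\bar z\|_2^2+\|\theta-\bar\theta\|_2^2,\qquad\kappa=\|z\|_{H^1}+\|\partial_1z\|_{H^1}+\|\theta\|_{H^2}.
\]
Then $\kappa\in L^2(0,T)$ and
\[
Z(t)\le Z(0)\exp\Big(C\int_0^t\big(1+\kappa(s)^{4/3}\big)ds\Big),\qquad0\le t\le T .
\]
\end{thm}
\begin{pf}
By \eqref{A2}, the nonlinear terms of a strong solution belong to $L^2_TL^2$, and so do $\partial_tz$ and $\partial_t\theta$. This justifies the energy estimate below.

The differences $\zeta=z-\bar z$ and $\vartheta=\theta-\bar\theta$ satisfy
\[
\begin{cases}
\partial_t\zeta^\pm+(\bar z^\mp\cdot\nabla)\zeta^\pm-\partial_1^2\zeta^\pm+\nabla(p-\bar p)=\vartheta e_2-(\zeta^\mp\cdot\nabla)z^\pm\\
\partial_t\vartheta+\bar u\cdot\nabla\vartheta=-\frac12(\zeta^++\zeta^-)\cdot\nabla\theta
\end{cases}
\]
We apply \eqref{A2} with $(f_1,f_2)$ equal to the components of $(\partial_1z,\zeta_1)$, $(\zeta_2,\partial_2z)$ and $(\nabla\theta,\zeta)$. Since $\partial_2\zeta_2=-\partial_1\zeta_1$, we obtain
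\[
\|(\zeta^\mp\cdot\nabla)z^\pm\|_2+\|\zeta^\pm\cdot\nabla\theta\|_2\le C\kappa\|\zeta\|_2^{1/2}\|\partial_1\zeta\|_2^{1/2}.
\]
Therefore
\[
Z'+2\|\partial_1\zeta\|_2^2\le CZ+C\kappa Z^{3/4}\|\partial_1\zeta\|_2^{1/2}\le\|\partial_1\zeta\|_2^2+C(1+\kappa^{4/3})Z,
\]
and the Gronwall lemma applies.
\hfill$\Box$
\end{pf}

\noindent{\sc Proof of Theorem \ref{main}.}
Suppose first that the data are in $H^\infty$. If $T^*$ were finite, Theorem \ref{Hm} with $m=4$ would bound $z$ and $\theta$ in $H^3$ on $[0,T^*)$, which is impossible. So the smooth solution is global.

For general data, consider the global smooth solutions starting from $S_nz_0$ and $S_n\theta_0$, where $\theta_0=0$ in the case of \eqref{MHD}. On every interval $[0,T]$ they are bounded, uniformly in $n$, in the spaces of the statement. This follows from Theorem \ref{H1} if $m=1$ and from Theorem \ref{Hm} if $m\ge2$; recall that $H^{m-1}\subset L^\infty$ for $m\ge3$.

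In particular, the corresponding functions $\kappa$ are bounded in $L^2(0,T)$. By Theorem \ref{uniq} the sequence is Cauchy in $C([0,T];L^2)$. This convergence is enough to pass to the limit in the quadratic terms written in divergence form, and the limit inherits the bounds by lower semicontinuity. It is a strong solution, so it is unique by Theorem \ref{uniq}.
\hfill$\Box$

\section{Auxiliary results}
We prove here the three linear lemmas used above. In the first one it is essential that the constant does not depend on $r$, $T$ or the drift.

\begin{lemma}\label{Lr}
Let $v,f,F,G,H\in C([0,T];H^\infty)$, with $\nabla\cdot v=0$ and
\[
\partial_tf+v\cdot\nabla f-\partial_1^2f=F+\partial_1(G+H).
\]
Then, for $2\le r<\infty$, we have $\sup_{0\le t\le T}\|f(t)\|_r\le CR$, where
\[
R=\|f(0)\|_r+\|F\|_{L^1_TL^r}+r^{1/2}\big(\|G\|_{L^2_TL^r}+\|H\|_{L^2_TL^2}\big)+r^{5/8}\|H\|_{L^{8/3}_TL^\infty_vL^4_h}.
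\]
\end{lemma}
\begin{pf}
We may assume $R>0$. Let $\rho=\|f\|_r$ and $a=\|H\|_{L^\infty_vL^4_h}$. At the times when $\rho>0$, put
\[
\varphi=(|f|/\rho)^{r/2},\qquad I=\|\partial_1\varphi\|_2^2=\frac{r^2}{4\rho^r}\int|f|^{r-2}|\partial_1f|^2dx .
\]
Notice that $\|\varphi\|_2=1$. We multiply the equation by $|f|^{r-2}f/\rho^r$, integrate by parts, and absorb the terms with $G$ and $H$ into half of the dissipation. Since $2(r-1)/r^2\ge1/r$, this gives
\[
\frac{\rho'}\rho+\frac Ir\le\frac{\|F\|_r}\rho+\frac r{\rho^2}\int(G^2+H^2)\Big(\frac{|f|}\rho\Big)^{r-2}dx .
\]
By the H\"older inequality, the integral involving $G$ is at most $\|G\|_r^2$.

For $H$ we use $(|f|/\rho)^{r-2}\le1+\varphi^2$. On each horizontal line,
\[
\|\varphi\|_{L^4_h}^2\le\sqrt2\,\|\varphi\|_{L^2_h}^{3/2}\|\partial_1\varphi\|_{L^2_h}^{1/2}.
\]
Integrating in $x_2$, we get
\[
\int H^2\varphi^2dx\le a^2\int\|\varphi\|_{L^4_h}^2dx_2\le\sqrt2\,a^2I^{1/4}.
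\]
By the Young inequality, $\sqrt2\,r\rho^{-2}a^2I^{1/4}\le I/r+Cr^{5/3}(a/\rho)^{8/3}$. Hence
\[
(\log\rho)'\le\frac{\|F\|_r}\rho+\frac{r(\|G\|_r^2+\|H\|_2^2)}{\rho^2}+C\Big(\frac{r^{5/8}a}\rho\Big)^{8/3}.
\]
On any time interval where $\rho\ge R$, the integral of the right hand side is at most an absolute constant. Since $\rho(0)\le R$, we conclude that $\rho\le CR$.
\hfill$\Box$
\end{pf}

The second lemma is an anisotropic form of the Br\'ezis-Gallouet-Wainger inequality \cite{BG,BW}; compare \cite{CLT,LT}.

\begin{lemma}\label{BGW}
Let $\|f\|_*^2=\|f\|_{H^1}^2+\|\partial_1f\|_{H^1}^2$ be finite. Then, for $2\le r<\infty$,
\[
\|f\|_\infty\le C(1+\|f\|_r)\,(e+\|f\|_*)^{4/r}.
\]
\end{lemma}
\begin{pf}
For $k\ge1$, the Cauchy-Schwarz inequality in the Fourier variables gives
\[
\|P_kf\|_\infty\le C\|f\|_*\Big(\int_{2^{k-1}\le|\xi|\le2^{k+1}}\frac{d\xi}{(1+\xi_1^2)|\xi|^2}\Big)^{1/2}\le C2^{-k/2}\|f\|_* .
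\]
Using the Bernstein inequality for $S_nf$, we obtain
\[
\|f\|_\infty\le C2^{2n/r}\|f\|_r+C2^{-n/2}\|f\|_* .
\]
It remains to choose $n$ such that $2^{n/2}\le e+\|f\|_*<2^{(n+1)/2}$.
\hfill$\Box$
\end{pf}

\begin{lemma}\label{heat}
Let $2\le q<\infty$ and $k\ge0$. Then
\[
\|P_k^hf\|_\infty\le C_q2^{k/q}\|P_k^hf\|_q^{1-\frac1q}\|\partial_2P_k^hf\|_q^{\frac1q}.
\]
Moreover, if $\partial_tw-\partial_1^2w=\partial_1F+G$ on $[0,T]$ and $w(0)=0$, then
\[
\|P_k^hw\|_{L^\infty_TL^q}\le C(1+T)\big(2^{-k}\|F\|_{L^\infty_TL^q}+4^{-k}\|G\|_{L^\infty_TL^q}\big).
\]
\end{lemma}
\begin{pf}
Let $f_k=P_k^hf$. For each $x_2$, the Bernstein inequality in $x_1$ gives
\[
\sup_{x_1}|f_k|^q\le C^q2^k\int|f_k|^qdx_1\le C^q2^kq\,\|f_k\|_q^{q-1}\|\partial_2f_k\|_q ,
\]
which is the first inequality.

For $k\ge1$ we have $\|e^{t\partial_1^2}P_k^hf\|_q\le Ce^{-c4^kt}\|f\|_q$ with an absolute $c>0$ (see \cite[Lemma 2.4]{BCD}, applied on each horizontal line). For $k=0$ the same bound holds without the exponential factor. Since $\|\partial_1P_k^hf\|_q\le C2^k\|P_k^hf\|_q$, the second inequality follows from the Duhamel formula.
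\hfill$\Box$
\end{pf}

\end{document}
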